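\documentclass[a4paper]{amsart}

\usepackage{amssymb,stmaryrd,hyperref}

\numberwithin{equation}{section}
\newtheorem{lma}{Lemma}[section]
\newtheorem{thm}[lma]{Theorem}
\newtheorem{cor}[lma]{Corollary}
\newtheorem{prp}[lma]{Proposition}
\newtheorem*{thm*}{Theorem}
\theoremstyle{definition}
\newtheorem{pgr}[lma]{}
\newtheorem{dfn}[lma]{Definition}
\newtheorem{exa}[lma]{Example}
\newtheorem{pbm}[lma]{Problem}

\newcommand{\NN}{\mathbb{N}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\ca}{$C^*$-algebra}
\newcommand{\stHom}{${}^*$-homomorphism}
\newcommand{\ihom}[1]{\llbracket #1 \rrbracket}
\newcommand{\eps}{\varepsilon}
\newcommand{\vs}{\varsigma}
\DeclareMathOperator{\Cu}{Cu}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\tr}{tr}
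\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Hom}{Hom}

\begin{document}

\title{Realizing abstract bivariant Cuntz semigroups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Antoine, Perera and Thiel proved that the category $\Cu$ is closed, and they proposed the internal-hom $\ihom{\Cu(A),\Cu(B)}$ as the target of a universal coefficient theorem.
We prove such a theorem.
If $A$ is separable and nuclear, $B$ is any \ca{}, and one of the two is $\cZ$-stable, then every soft element of $\ihom{\Cu(A),\Cu(B)}$ comes from an order-zero map, which is unique up to a uniform version of Cuntz equivalence.
Softness cannot be omitted from either assertion.

For separable, nuclear domains that absorb the Jacelon-Razak algebra, and for arbitrary codomains, we lift the tensor-hom adjunction of $\Cu$ to \stHom{s}.
For unital, classifiable \ca{s} we realize every element of the internal-hom.
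\end{abstract}

\maketitle

\section{Introduction}

The Cuntz semigroup $\Cu(A)$ records how the positive elements in the stabilization of a \ca{} $A$ compare with one another.
It sees the ideals of $A$ together with the quasitraces on them, which makes it a natural invariant outside the simple setting.
Coward, Elliott and Ivanescu \cite{CEI} placed it in a category $\Cu$, and Antoine, Perera and Thiel \cite{APT18} equipped this category with a tensor product.

The main theorem of \cite{APT} states that $\Cu$ is closed:
there are $\Cu$-semigroups $\ihom{T,P}$ and natural bijections
\begin{equation}\label{eq:adj}
\Cu(S\otimes T,P)\cong\Cu\big(S,\ihom{T,P}\big).
\end{equation}
The resulting products were analysed in \cite{APTII}, and $\Cu$ was shown to be complete and cocomplete in \cite{APTultra}.
The declared purpose of $\ihom{\Cu(A),\Cu(B)}$ is to take the place of $\Hom(K_*(A),K_*(B))$ in a universal coefficient theorem (UCT).
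Each order-zero map $\varphi\colon A\to B\otimes\KK$ has a class $\Cu(\varphi)$ in this semigroup, and \cite[Problem~6.7]{APT} asks for the properties of this assignment, in particular for its range.
Surjectivity was obtained there for UHF-algebras of infinite type, the Jiang-Su algebra $\cZ$ and the Jacelon-Razak algebra $\cW$.

Related lifting theorems restrict both algebras.
Robert \cite{Rob12} treats certain limits of one-dimensional NCCW-complexes as domains, with codomains of stable rank one.
Gabe \cite{Gab} treats the traceless case, and \cite{BBSTWW,CGSTW} treat simple codomains.
Closest to our work is the recent solution of Robert's problem in \cite{OAIa}, which lifts \emph{isomorphisms} between the trace cones, or equivalently the Cuntz semigroups, of two separable, nuclear, stable, $\cW$-stable \ca{s}.

In this paper we strengthen \eqref{eq:adj} to a theorem about maps of \ca{s}, with no condition on the codomain.
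Let $\approx$ denote approximate unitary equivalence.

\begin{thm*}[\ref{thm:W}, \ref{thm:Kunneth}, \ref{cor:adj}]
Let $A$ be separable, nuclear and $\cW$-stable, and let $B$ be any \ca.
Then the natural maps
\[
\Hom(A,B\otimes\KK)/{\approx}\ \to\Cu\big(\Cu(A),\Cu(B)\big),\qquad
\Cu(A)\otimes\Cu(B)\to\Cu(A\otimes B)
\]
are a bijection and an isomorphism.
Hence, for every separable, nuclear $A'$,
\[
\Hom(A\otimes A',B\otimes\KK)/{\approx}\ \cong\ \Cu\big(\Cu(A),\ihom{\Cu(A'),\Cu(B)}\big).
\]
\end{thm*}

By Elliott's intertwining argument, this contains the theorem of \cite{OAIa}.
Note that $B$ may have quasitraces that are not traces, a phenomenon exhibited in \cite{OAIb}.

Behind this result lies a description of the internal-hom itself.
We modify the comparison of order-zero maps due to Bosa, Tornetta and Zacharias \cite{BTZ}, and obtain a positively ordered monoid $\Cu(A,B)$ with $\Cu(\CC,B)=\Cu(B)$, together with a map $\kappa\colon\Cu(A,B)\to\ihom{\Cu(A),\Cu(B)}$;
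see Definition~\ref{dfn:biv}.
Our UCT reads as follows.

\begin{thm*}[\ref{thm:UCT}]
Let $A$ be a separable, nuclear \ca{}, and let $B$ be a \ca.
If $A$ or $B$ is $\cZ$-stable, then $\kappa$ restricts to an order-isomorphism
\[
\kappa^{-1}\big(\ihom{\Cu(A),\Cu(B)}_{\mathrm{soft}}\big)\ \xrightarrow{\ \cong\ }\ \ihom{\Cu(A),\Cu(B)}_{\mathrm{soft}}.
\]
\end{thm*}

Neither simplicity nor the Rosenberg-Schochet UCT is assumed.
One would like $\kappa$ to be an isomorphism outright, but this is false.
Injectivity fails because of $K_1$, and surjectivity fails already for $A=\cW$;
see Subsection~\ref{sec:exa}.
For unital, simple, separable, nuclear, $\cZ$-stable algebras, however, $\kappa$ is bijective over all noncompact elements, and it is surjective if $A$ satisfies the Rosenberg-Schochet UCT;
see Theorem~\ref{thm:simple}.

The proof has three stages.
In Section~\ref{sec:circ} we compare order-zero maps by traces: Hahn-Banach separation produces a family of approximate intertwiners, and a circular system merges them into one.
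In Section~\ref{sec:elem} we approximate the identity of $A$ by maps $\bigoplus_k\theta_k\otimes y_k$ with matrix-valued $\theta_k$.
This reduces questions about maps to questions about the positive elements $y_k$, and it is the reason why $B$ can be arbitrary.
In Section~\ref{sec:UCT} we pass from approximate to actual maps.

Several ideas are borrowed.
Merging a family of operators by free or random coefficients goes back to Haagerup and Thorbj{\o}rnsen \cite{Haa,HT99}, and Ozawa \cite{Oza} used it to study traces on ultrapowers.
Separation arguments for nuclear maps are due to Kirchberg (see \cite{KR}), and their von Neumann algebraic input is related to \cite{CGNN}.
Convex separation, models on cones and intertwining of subsequences are also used in \cite{OAIa}, where uniqueness is derived from ideal-related stable uniqueness theorems.
We do not use the results of that paper.
Further sources are named where they are needed.

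\section{Preliminaries}

We write $\KK$ for the compact operators, $\cU$ for the UHF-algebra $M_{2^\infty}$, and $\tr$ for the tracial states of $\cU$, $\cZ$ and matrix algebras.
The algebra $\widetilde A$ is obtained by adjoining a new unit, even if $A$ is unital.
Maps into $D$ or $M_n(D)$ are viewed as maps into $D\otimes\KK$, where direct sums are formed and where $\approx$ is understood.

\subsection{Bivariant \texorpdfstring{$\Cu$}{Cu}-semigroups}

\begin{pgr}
We follow the terminology of \cite{APT}.
In particular, $\Cu[S,T]$ is the set of generalized $\Cu$-morphisms, and $f\prec g$ means that $f(x')\ll g(x)$ whenever $x'\ll x$.
Elements of $\ihom{S,T}$ are classes of \emph{paths} $f=(f_\lambda)_{\lambda\in\QQ\cap(0,1)}$, that is, of $\prec$-increasing families in $\Cu[S,T]$.
One has $[f]\leq[g]$ precisely when each $f_\lambda$ is below some $g_\mu$.
The compact elements are the classes of constant paths, which correspond to $\Cu$-morphisms.

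An element $x$ is \emph{soft} if each $x'\ll x$ satisfies $(k+1)x'\leq kx$ for some $k\geq1$.
Generalized $\Cu$-morphisms preserve softness.
By \cite[Lemma~3.16]{APT}, $[f]$ is soft if and only if for every $\lambda$ there are $k$ and $\mu$ with $(k+1)f_\lambda\leq kf_\mu$.
\end{pgr}

\begin{pgr}\label{pgr:states}
A \emph{state} on a positively ordered monoid is an order-preserving monoid map $\vs$ into $[0,\infty]$.
If $c<1$ and $\vs(x)\leq c\,\vs(y)$ for all states, then $(N+1)x\leq Ny$ for some $N\geq 1$;
see \cite[Proposition~2.1]{OPR}.
A \emph{functional} on a $\Cu$-semigroup is a state that preserves suprema of increasing sequences.
For any state $\vs$, the map $x\mapsto\sup_{x'\ll x}\vs(x')$ is a functional.
\end{pgr}

\subsection{Traces and \texorpdfstring{$\cZ$}{Z}-stability}

\begin{pgr}
Let $T(D)$ denote the set of all lower semicontinuous traces $D_+\to[0,\infty]$, not necessarily densely finite.
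With $d_\tau(a)=\lim_n\tau(a^{1/n})$, we have $\tau(a)=\int_0^\infty d_\tau((a-t)_+)\,dt$.
If $D$ is exact, then every functional on $\Cu(D)$ is $d_\tau$ for a unique $\tau\in T(D)$;
see \cite[Remark~4.3, Theorem~4.4]{ERS}.
Every trace on $D\otimes\cZ$ has the form $\tau\otimes\tr=\tau\circ(\id\otimes\tr)$.

We write $J_\tau$ for the closed ideal generated by the positive elements of finite trace.
For $a\in(J_\tau)_+$ and $\eps>0$ we have $d_\tau((a-\eps)_+)<\infty$, while $\tau$ and $d_\tau$ are infinite outside $J_\tau$.
\end{pgr}

\begin{pgr}\label{pgr:Z}
Let $D$ be $\cZ$-stable.
Fix an isomorphism $\gamma\colon D\otimes\cZ\to D$ such that $a\mapsto\gamma(a\otimes1)$ is approximately unitarily equivalent to $\id_D$.
By \cite{Ror} and \cite[Proposition~6.2]{ERS}, $\Cu(D)$ has \emph{strict comparison}:
if $c<1$ and $\xi(x)\leq c\,\xi(y)$ for all functionals $\xi$, then $x\leq y$.
For soft $x$ one may therefore take $c=1$.

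For $r\in[0,\infty]$, set $r\cdot[a]:=[\gamma(a\otimes e_r)]$, where $e_r$ represents the soft element of rank $r$ in $\Cu(\cZ)$.
Then $r\cdot x$ is the unique soft element with $\xi(r\cdot x)=r\xi(x)$ for all $\xi$.
The map $(r,x)\mapsto r\cdot x$ is a $\Cu$-bimorphism;
in particular, $r'\cdot x'\ll r\cdot x$ if $r'<r$ and $x'\ll x$.
We have $1\cdot x\leq x\leq r\cdot x$ for $r>1$.
Generalized $\Cu$-morphisms between Cuntz semigroups of $\cZ$-stable algebras commute with this multiplication.
\end{pgr}

\subsection{Order-zero maps}

\begin{pgr}
Order-zero maps are understood to be completely positive and contractive (c.p.c.).
By \cite{WZ}, an order-zero map $\varphi\colon A\to D$ has the form $h_\varphi\pi_\varphi$, with a \stHom{} $\pi_\varphi$ and a commuting positive contraction $h_\varphi$ in $M(C^*(\varphi(A)))\subseteq D^{**}$.
It corresponds to a \stHom{} $\hat\varphi$ on the cone $CA=C_0((0,1],A)$ with $\hat\varphi(h_0\otimes a)=\varphi(a)$, where $h_0(s)=s$.
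We set $g(\varphi):=g(h_\varphi)\pi_\varphi$ and $\varphi_t:=(h_\varphi-t)_+\pi_\varphi$.
The induced generalized $\Cu$-morphism is $\Cu[\varphi]$, and $\Cu(\varphi)$ is the class of the path $(\Cu[\varphi_{1-\lambda}])_\lambda$;
see \cite[Theorem~6.3]{APT}.

For positive contractions $a,b$ and a contraction $v$ we have the standard estimates
\begin{align}
(v^*av-t)_+&\precsim(a-t)_+, & (a-t-\|a-b\|)_+&\precsim(b-t)_+, \label{eq:cut1}\\
\varphi_s((a-t)_+)&\precsim(\varphi(a)-st)_+, & (\varphi(a)-t)_+&\precsim\varphi_t((a-t)_+). \label{eq:cut2}
\end{align}
\end{pgr}

As in \cite{BTZ}, for maps $\varphi,\psi\colon A\to D$ we write $\varphi\precsim\psi$ if $\varphi$ is a point-norm limit of maps $v^*\psi(\cdot)v$ with $v\in D$.
We call the elements $v$ \emph{witnesses}.
This relation is transitive, and it passes to point-norm limits in $\varphi$.

\begin{lma}\label{lma:basic}
Let $\varphi,\psi\colon A\to D$ be order-zero maps with $\varphi\precsim\psi$. Then:
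\begin{enumerate}
\item We have $\theta\varphi\precsim\theta\psi$ for every order-zero map $\theta$ defined on $D$.
\item We have $\varphi\otimes_{\max}\id_E\precsim\psi\otimes_{\max}\id_E$ for all $E$. In particular, $\Cu[\varphi]\leq\Cu[\psi]$.
\item If $\psi$ is a \stHom, then the witnesses can be chosen contractive.
\end{enumerate}
\end{lma}
\begin{proof}
For (1), use that $\theta^{1/m}(v)^*\theta(x)\theta^{1/m}(v)\to\theta(v^*xv)$ as $m\to\infty$.
Next, take $u$ far out in an approximate unit of $A$, then a good enough witness $v$, and then $m$ large.
The element $v'=\psi^{1/m}(u)v$ is again a witness, and the completely positive map $v'^*\psi(\cdot)v'$ has norm at most $\|v^*\psi(u^2)v\|$, which is close to $\|\varphi(u^2)\|\leq1$.
This uniform bound reduces (2) to algebraic tensors, where it is clear.
It also gives~(3).
\end{proof}

\begin{dfn}\label{dfn:biv}
For order-zero maps $\varphi,\psi\colon A\to B\otimes\KK$, we write $\varphi\preccurlyeq\psi$ if for each $\eps>0$ there is $\delta>0$ with $\varphi_\eps\precsim\psi_\delta$.
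Antisymmetrizing this preorder and using direct sums, we obtain a positively ordered monoid $\Cu(A,B)$.
By Lemma~\ref{lma:basic}(2), the formula $\kappa([\varphi]):=\Cu(\varphi)$ defines an additive, order-preserving map
\[
\kappa\colon\Cu(A,B)\to\ihom{\Cu(A),\Cu(B)}.
\]
\end{dfn}

Note that $\varphi\preccurlyeq\psi$ implies $\varphi\precsim\psi$.
Example~\ref{exa:WW} shows why the finer relation is needed.

\subsection{Sequence algebras}

\begin{pgr}\label{pgr:seq}
Let $E_\infty=\ell^\infty(E)/c_0(E)$, and let $x=(x_n)$ and $y=(y_n)$ be positive contractions in it.
If $x_n\precsim(y_n-\delta)_+$, then $x_n$ is a limit of elements $v^*y_nv$ with $\|v\|\leq\delta^{-1/2}$.
Hence $x\precsim y$ if this holds for a fixed $\delta>0$ and almost all $n$.
Conversely, if $x\precsim y$ and $\eps>0$, then there is $\delta>0$ with $(x_n-\eps)_+\precsim(y_n-\delta)_+$ for almost all $n$.
In particular, the natural map $\iota\colon\Cu(E)\to\Cu(E_\infty)$ is an order-embedding.

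A function $\vartheta\colon\NN\to\NN$ tending to infinity induces an endomorphism $\vartheta^*$ of $E_\infty$, given by $(x_n)\mapsto(x_{\vartheta(n)})$, which fixes $E$.
\end{pgr}

\begin{lma}\label{lma:seq}
Let $C$ be separable, let $E$ be stable, and let $\Phi,\Psi\colon C\to E_\infty$ be \stHom{s}. Then:
\begin{enumerate}
\item If $\Phi\precsim\Psi$, then $\Psi\approx\Phi\oplus\rho$ for a \stHom{} $\rho\colon C\to E_\infty$.
\item If $\Phi\approx\Psi$, then $\Phi$ and $\Psi$ are conjugate by a unitary in $(\widetilde E)_\infty$.
\item If $\Phi\approx\vartheta^*\Phi$ for all $\vartheta$, then $\Phi$ is unitarily equivalent to a \stHom{} $C\to E$.
\end{enumerate}
\end{lma}
\begin{proof}
(1): Lemma~\ref{lma:basic}(3) and a diagonal argument give a contraction $v\in E_\infty$ with $v^*\Psi(\cdot)v=\Phi$.
Then $|\Psi(c)v-v\Phi(c)|^2=\Phi(c)^*(v^*v-1)\Phi(c)\leq0$.
Thus $\Psi(c)v=v\Phi(c)$ and $v^*v\Phi(c)=\Phi(c)$.
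It follows that $\rho:=(1-vv^*)\Psi$ is a \stHom, and that the unitary
\[
\begin{pmatrix} v&(1-vv^*)^{1/2}\\ -(1-v^*v)^{1/2}&v^*\end{pmatrix}
\]
conjugates $\Phi\oplus\rho$ to $\Psi\oplus0$.

(2): Consider the elements $\Psi(e)U\Phi(e)$, where $U$ runs through the implementing unitaries and $e$ through an approximate unit.
A diagonal argument gives a contraction $v\in E_\infty$ with $v\Phi(\cdot)v^*=\Psi$ and $|v|\Phi=\Phi$.
The stable algebra $E$ lies in the closure of the invertible elements of $\widetilde E$;
see \cite[Lemma~4.3.2]{BRTTW}.
Hence $v=u|v|$ for a unitary $u\in(\widetilde E)_\infty$, and $u\Phi(\cdot)u^*=\Psi$.

(3): In view of (2), this is Gabe's reparametrization theorem \cite[Theorem~4.3]{Gab}.
\end{proof}

\section{Comparison through circular systems}\label{sec:circ}

In this section we show that a strict inequality of ranks between two order-zero maps implies subequivalence, at first only for special codomains.
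The following separation lemma will be used twice.

\begin{lma}\label{lma:factor}
Let $D$ be a \ca, let $\mathcal G\subseteq(D_{\mathrm{sa}})^m$, and let $y\in(\widetilde D_{\mathrm{sa}})^m$. Assume:
\begin{enumerate}
\item For each central projection $z\in D^{**}$, the set $z\mathcal G$ lies in the weak${}^*$-closure of $\mathcal G$.
\item If $M$ is the factor generated by a factor representation of $\widetilde D$, and if $\omega_1,\dots,\omega_m$ are normal positive functionals on $M$ with $\sum_i\omega_i(g_i)\geq0$ for all $g\in\mathcal G$, then $\sum_i\omega_i(y_i)\geq0$.
\end{enumerate}
Then, for each $\eps>0$, there is a finite positive linear combination $g$ of elements of $\mathcal G$ with $g_i\leq y_i+\eps$ for all $i$.
\end{lma}
\begin{proof}
Otherwise, the convex cone generated by $\mathcal G$ misses the open convex set of tuples $x$ for which all $y_i+\eps-x_i$ are positive and invertible.
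Separation gives a tuple $\omega$ of positive functionals on $\widetilde D$ with $\sum_i\omega_i(1)=1$, with $\omega\geq0$ on $\mathcal G$, and with $\omega(y)<0$.
The first two conditions define a compact convex set, so we may assume that $\omega$ is an extreme point of this set.
By (1), for every central projection $z\in\widetilde D^{**}$ both $\omega(z\,\cdot)$ and $\omega((1-z)\,\cdot)$ are nonnegative on $\mathcal G$.
Extremality gives $\sum_i\omega_i(z)\in\{0,1\}$.
Thus $\sum_i\omega_i$ is a factor state, and its GNS representation contradicts (2).
\end{proof}

We always equip a factor $M$ with its faithful normal trace $\tau$.
This trace is semifinite in types I and II, and it is infinite on $M_+\setminus\{0\}$ in type III.
Recall that an infinite projection in $M$ contains infinitely many orthogonal copies of each $\sigma$-finite projection, and that the $\sigma$-finite projections increase to~$1$.

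Let $\ell_1,\ell_2,\dots$ be the creation operators on the full Fock space of $\ell^2(\NN)$.
They are isometries with orthogonal ranges.
Let $\cC$ be the unital \ca{} generated by the circular system $\zeta_j:=\ell_{2j-1}+\ell_{2j}^*$.
It is exact, being contained in $\mathcal O_\infty$.

\begin{prp}\label{prp:circ}
Let $A$ be separable and nuclear, let $D$ be a \ca, and let $\varphi,\psi\colon A\to D$ be order-zero maps.
Assume that there is $c<1$ with $d_\tau(\varphi(a))\leq c\,d_\tau(\psi(a))$ for all $a\in A_+$ and $\tau\in T(D)$.
Then $\varphi\otimes1\precsim\psi\otimes1$ in $D\otimes\cC$.
\end{prp}
\begin{proof}
We may assume that $c>0$ is rational.
Let $D_\varphi$ and $D_\psi$ be the hereditary subalgebras generated by the two ranges, let $p,q\in D^{**}$ be their supports, and set $X:=\overline{D_\psi DD_\varphi}$.
Extend $\pi:=\pi_\varphi$ and $\rho:=\pi_\psi$ to $\widetilde A$ by $\pi(1)=p$ and $\rho(1)=q$.
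Put $\delta_a(v):=\rho(a)v-v\pi(a)$.

\smallskip\noindent
\emph{Claim: Given a finite set $F\subseteq A$, a positive contraction $e\in D_\varphi$ and $\eps>0$, there are finitely many $v_j\in X$ such that}
\begin{gather*}
\sum_jv_j^*v_j\leq1+\eps,\qquad \sum_jev_j^*v_je\geq e^2-\eps,\qquad \sum_jv_jv_j^*\leq c+\eps,\\
\sum_j\sum_{a\in F}\big(\delta_a(v_j)^*\delta_a(v_j)+\delta_a(v_j)\delta_a(v_j)^*\big)\leq\eps.
\end{gather*}

We apply Lemma~\ref{lma:factor} to $y=(1,-e^2,c,0)$ and to the tuples
\[
Q(v):=\Big(v^*v,\ -ev^*ve,\ vv^*,\ \sum_{a\in F}\big(\delta_a(v)^*\delta_a(v)+\delta_a(v)\delta_a(v)^*\big)\Big),\qquad v\in X.
\]
By Kaplansky's density theorem, $Q(v)$ lies in the weak${}^*$-closure of $Q(X)$ for all $v\in qD^{**}p$.
As $zQ(v)=Q(zv)$, condition (1) holds.

Let $M$ and $\omega$ be as in condition (2).
We keep the same notation for images in $M$, so that $\omega(Q(v))\geq0$ for all $v\in qMp$.
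Expanding the products shows that $Q(v)$ is a linear, point-weak${}^*$ continuous function of the pair of maps
\[
\big(v^*\rho(\cdot)v,\ v\pi(\cdot)v^*\big)
\]
from $\widetilde A$ to $M$.
Let $\mathcal P$ be the point-weak${}^*$ closed convex cone generated by these pairs.
Then $\omega\circ Q\geq0$ on $\mathcal P$.
It suffices to find $k\in qMq$ that commutes with $\rho(\widetilde A)$ and satisfies $0\leq k\leq c$ and $(\pi,k\rho)\in\mathcal P$.
Indeed, the value of $Q$ on this pair is $(p,-e^2,k,0)\leq y$, whence $\omega(y)\geq0$.

For $a\in A_+$, the elements $\varphi(a)$ and $\pi(a)$ have the same support, and so do $\psi(a)$ and $\rho(a)$.
The hypothesis therefore gives $\tau\pi\leq c\,\tau\rho$ on $A_+$, where $\tau$ is the trace of $M$.
Let $J:=J_{\tau\rho}\subseteq A$, and let $p_J$ and $q_J$ be the supports of $\pi(J)$ and $\rho(J)$.

\smallskip\noindent
\emph{Step 1: We have $((p-p_J)\pi,0)\in\mathcal P$.}
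Let $f$ be a pure state of $A$ that vanishes on $J$, and let $r\in M$ be a $\sigma$-finite projection.
By excision \cite{AAP}, there is a net of positive contractions $b\in A$ with $f(b)=1$ and $\|bab-f(a)b^2\|\to0$ for $a\in A$.
For $t<1$ we have $(b-t)_+\notin J$.
So the spectral projection of $\rho(b)$ for $(t,1]$ has infinite trace, and it contains infinitely many orthogonal copies of $r$.
We obtain a net of partial isometries $s\in qM$ such that $s^*s=r$, such that $s^*\to0$ strongly, and such that $\|s^*\rho(a)s-f(a)r\|\to0$ for $a\in A$.

Given finitely many $c_j\in A$ and $x_j\in pMp$, consider $v=\sum_j\rho(c_j)sx_j$.
Taking the limit in $s$ and then letting $r$ increase to $1$, we get $(\Theta,0)\in\mathcal P$ for
\begin{equation}\label{eq:elemcp}
\Theta(a)=\sum_{i,j}f(c_i^*ac_j)\,x_i^*x_j.
\end{equation}
On $A$, the map $(p-p_J)\pi$ factors through the nuclear algebra $A/J$.
It is thus a limit of compositions of completely positive maps $A/J\to M_n\to pMp$.
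The second map is a sum of maps $(t_{ij})\mapsto\sum t_{ij}x_i^*x_j$.
The first corresponds to a positive functional on $M_n(A/J)$, so by the theorems of Krein-Milman and Kadison it is a limit of sums of maps $a\mapsto(f(c_i^*ac_j))_{i,j}$.
Hence, for $u\in A_+$, the map $a\mapsto(p-p_J)\pi(uau)$ on $\widetilde A$ is a limit of sums of maps \eqref{eq:elemcp}.
Now let $u$ run through an approximate unit.

\smallskip\noindent
\emph{Step 2: We have $(p_J\pi,k\rho)\in\mathcal P$ for some $k$ as above.}
Let $N\subseteq q_JMq_J$ be the weak closure of $\rho(J)$.
It is injective, and $\tau$ is semifinite on it.
If $b\in J_+$ is a contraction with $\tau\rho(b)<\infty$, then $\tau\pi(b\cdot b)$ and $\tau\rho(b\cdot b)$ are bounded normal functionals on $J^{**}$.
Hence $\tau\pi(x^{1/2}b^2x^{1/2})\leq c\,\tau\rho(x)$ for $x\in J^{**}_+$.
Letting $b$ tend strongly to $1$, we get $\tau\pi\leq c\,\tau\rho$ on $J^{**}_+$.
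Consequently, there is a normal \stHom{} $\pi'\colon N\to M$ with $\tau\pi'\leq c\tau$ and $\pi'(q_J\rho(a))=p_J\pi(a)$ for $a\in\widetilde A$.

Let $N_0$ be the union of the corners of $N$ given by projections of finite trace.
By Connes' theorem \cite{Con}, there is a net of finite-dimensional subalgebras $F_i\subseteq N_0$ such that each $x\in N_0$ is a $\|\cdot\|_2$-limit of elements $x_i\in F_i$.

Write $c=m/n$, and let $(e_{st})$ be matrix units for a simple summand of $F_i$.
Comparing traces in the factor, we find a partial isometry $W\in M_{m,n}(M)$ with $W^*W=\pi'(e_{11})\otimes1_n$ and $WW^*\leq e_{11}\otimes1_m$.
For each entry $w$ of $W$, form $v=n^{-1/2}\sum_se_{s1}w\pi'(e_{1s})$.
Doing this for all summands, we get a finite family of elements $v\in q_JMp_J$ with
\[
xv=v\pi'(x)\ \ (x\in F_i),\qquad \sum v^*v=\pi'(1_{F_i}),\qquad k_i:=\sum vv^*\leq c\,1_{F_i}.
\]
The maps $\Theta_i(x)=\sum v^*xv$ and $\Theta_i'(x)=\sum v\pi'(x)v^*$ on $N$ are c.p.c.\ and do not increase the trace.
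So they are $\|\cdot\|_2$-contractive.
For $x\in F_i$ we have $\Theta_i(x)=\pi'(x)$ and $\Theta_i'(x)=k_ix=xk_i$.
For $x\in N_0$ these identities therefore hold asymptotically in $\|\cdot\|_2$, and hence in the weak${}^*$-topology.

Let $(\Theta,\Theta',k)$ be a weak${}^*$-cluster point of $(\Theta_i,\Theta_i',k_i)$.
Then $k$ commutes with $N$, and $\Theta(x)=\pi'(x)$ and $\Theta'(x)=kx$ for $x\in N_0$.
Since $\Theta(q_J)\leq p_J$ and $\Theta'(q_J)=k$, both $\Theta(q_J-r)$ and $\Theta'(q_J-r)$ tend to $0$ as projections $r\in N_0$ increase to $q_J$.
By the Cauchy-Schwarz inequality, the two identities extend to $N$.
Evaluating them at $q_J\rho(a)$ proves Step~2.
Adding the pairs from the two steps proves the Claim.

\smallskip
Given $v_j$ as in the Claim, set $S:=\sum_jv_j\otimes\zeta_j=L+L'$, where $L=\sum_jv_j\otimes\ell_{2j-1}$.
Then $L^*L=\sum_jv_j^*v_j\otimes1$ and $L'L'^*=\sum_jv_jv_j^*\otimes1$.
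We suppress `$\otimes1$' from now on.
The same computation gives $\|\rho(a)S-S\pi(a)\|\leq2\eps^{1/2}$ for $a\in F$.
Fix $t>0$ with $(1+t)c<1$.
From $L^*L\leq(1+t^{-1})S^*S+(1+t)L'^*L'$ we get
\[
\big(1-(1+t)(c+\eps)\big)e^2\leq(1+t^{-1})\,eS^*Se+\eps.
\]

Now let $\eps_n\to0$, let $F_n$ increase to a dense subset of $A$, and let $(e_n)$ be an approximate unit of $D_\varphi$ that is quasicentral for $\pi(A)$.
The elements $T=(S_ne_n)$ and $e=(e_n)$ of $(D^{**}\otimes\cC)_\infty$ satisfy $\rho(a)T=T\pi(a)$, $e\pi(a)=\pi(a)e$ and $e^2\leq KT^*T$ for a constant $K$.
Thus $V:=T(T^*T+\eta)^{-1/2}e$ satisfies $\rho(a)V=V\pi(a)$ and $\|V^*V-e^2\|\leq K\eta$.
For a positive contraction $u\in A$ and $b=\varphi^{1/2}(u)$, it follows that
\[
\|(Vb)^*\rho(a)(Vb)-\varphi(uau)\|\leq K\eta\|a\|.
\]
Passing to coordinates, we see that $\varphi$ is a limit of maps $w^*\rho(\cdot)w$ with $w$ in the closure of $X\odot\cC$.
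Each such $w$ is a limit of elements $h_\psi^{1/2}w'$ with $w'\in X\odot\cC$, and these give the maps $w'^*\psi(\cdot)w'$.
\end{proof}

\begin{cor}\label{cor:exact}
Let $A$ be separable and nuclear, and let $E$ be separable, exact and $\cZ$-stable.
If order-zero maps $\varphi,\psi\colon A\to E_\infty$ satisfy the hypothesis of Proposition~\ref{prp:circ}, then $\varphi\precsim\psi$.
The same holds for maps into $E$.
\end{cor}
\begin{proof}
Say that $E'$ \emph{absorbs} a unital algebra $R$ if, given $v\in E'\otimes R$, $\eps>0$ and finitely many $x_i,y_i\in E'$, there is $w\in E'$ with $\|w\|\leq\|v\|$ and
\[
\|w^*x_iw-y_i\|\leq\|v^*(x_i\otimes1)v-y_i\otimes1\|+\eps.
\]
In this case, arguing in each coordinate, subequivalence in $(E'\otimes R)_\infty$ of two maps into $E'_\infty$ implies subequivalence in $E'_\infty$.
Since $\cZ$ and $\cU$ are strongly self-absorbing, $E$ absorbs $\cZ$, and $E':=E\otimes\cU\otimes\KK$ absorbs $\cU$.

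By \cite[Theorem~A]{HT05}, norms of polynomials in independent Gaussian matrices converge almost surely to the norms of the same polynomials in a semicircular system.
Using matrices of size $2^n$, we get a unital \stHom{} $\cC\to\cU_\infty$.
As $E'$ is exact, it induces a \stHom{} $E'\otimes\cC\to(E'\otimes\cU)_\infty$ that fixes $E'$.
Hence $E'$ absorbs $\cC$.

There is a nonzero order-zero map $\theta\colon\cU\to\cZ$, because $\cZ$ contains the dimension drop algebra $Z_{2^\infty,3^\infty}$;
see \cite{RW}.
Put $r=d_{\tr}(\theta(1))$, and choose projections $p,q\in\cU\otimes\KK$ with $c\tr(p)<\tr(q)<r^{-1}<\tr(p)$.
Apply Proposition~\ref{prp:circ} to $\varphi\otimes p$ and $\psi\otimes q$.
By exactness of $\cC$, we may map the witnesses into $(E'\otimes\cC)_\infty$.
Thus $\varphi\otimes p\precsim\psi\otimes q$ in $E'_\infty$.
Using strict comparison in $\cZ$ at the outer steps, and Lemma~\ref{lma:basic}(1) in the middle, we get
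\[
\varphi\otimes1\precsim\varphi\otimes\theta(p)\precsim\psi\otimes\theta(q)\precsim\psi\otimes1
\]
in $(E\otimes\cZ\otimes\KK)_\infty$.
Compress to $(E\otimes\cZ)_\infty$ and absorb $\cZ$.
For maps into $E$, pass to a coordinate.
\end{proof}

\section{Elementary approximations}\label{sec:elem}

In this section we build approximately order-zero maps from matrix models.
We then use them to remove all assumptions on the codomain from the comparison theorem.

\subsection{Matrix models}

For a positive matrix $x$, let $\rk_t(x)$ be the rank of $(x-t)_+$.
Given a finite set $F\subseteq\widetilde A$ and $\eta>0$, an \emph{$(F,\eta)$-model} is a c.p.c.\ map $\theta$ from $\widetilde A$ to a matrix algebra such that $\|\theta(1)\theta(ab)-\theta(a)\theta(b)\|\leq\eta$ for $a,b\in F$.
Direct sums of $(F,\eta)$-models are $(F,\eta)$-models.

The next lemma adapts an argument of \cite{SWW} to unbounded traces.

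\begin{lma}\label{lma:model}
Let $A$ be separable and nuclear, and let $\tau\in T(A)$.
Consider finitely many positive contractions $a_i\in A$ and numbers $0<s_i<t_i$ and $r_i\geq0$, where $r_i=0$ or $r_i<d_\tau((a_i-t_i)_+)$.
Then, for all $F$ and $\eta$, there are an $(F,\eta)$-model $\theta$ and $w>0$ such that
\[
w\rk_{s_i}\theta(a_i)\geq r_i\quad\text{and}\quad w\rk_{t_i}\theta(a_i)\leq d_\tau((a_i-s_i)_+)\quad\text{for all }i.
\]
\end{lma}
\begin{proof}
Let $u$ run through a quasicentral approximate unit of $J:=J_\tau$ with $d_\tau(u)<\infty$.
Assume that $(a_i-t_i)_+\in J$.
Let $t'>t_i$, and let $g$ be a continuous $[0,1]$-valued function that is $0$ on $[0,t_i]$ and $1$ on $[t',\infty)$.
Then $g(a_i)ua_iug(a_i)\to g(a_i)^2a_i$.
By \eqref{eq:cut1} and lower semicontinuity, $\liminf_ud_\tau((ua_iu-s_i)_+)\geq d_\tau((a_i-t')_+)$.
We can therefore fix $u$, commuting with $F$ as well as we wish, such that $d_\tau((ua_iu-s_i)_+)>r_i$ whenever $r_i>0$ and $(a_i-t_i)_+\in J$.

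If $d_\tau(u)=0$, put $\theta'=0$ and $w=1$.
Otherwise, $\tau/d_\tau(u)$ gives a tracial state on the unitization of $\overline{uAu}$.
Let $A_0$ be the quotient by its kernel.
Traces on nuclear algebras are amenable; see \cite[Chapter~6]{BO}.
So there is a unital completely positive map $\beta=(\beta_n)\colon A_0\to\prod_nM_{k_n}$ such that $\tr\circ\beta_n$ converges to this state, and such that $\beta$ is multiplicative modulo the ideal $I$ of $\|\cdot\|_2$-null sequences.
For $(e_n)$ far out in a quasicentral approximate unit of $I$, all the maps
\[
\theta_n(a):=(1-e_n)\beta_n(uau)(1-e_n)
\]
are $(F,\eta)$-models.
The spectral distribution of $\theta_n(a_i)$ converges weakly to that of $ua_iu$.
With $w_n=d_\tau(u)/k_n$, we obtain
\[
\limsup_nw_n\rk_{t_i}\theta_n(a_i)\leq d_\tau((ua_iu-s_i)_+)\leq\liminf_nw_n\rk_{s_i}\theta_n(a_i).
\]
The middle term is at most $d_\tau((a_i-s_i)_+)$.
If it vanishes, then $\|\theta_n(a_i)\|\leq s_i$ for all $n$.
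Take $\theta'=\theta_n$ and $w=(1-\eps)w_n$, with $\eps$ small and $n$ large.
Then $\theta'$ satisfies all upper bounds, as well as the lower bounds for those $i$ with $(a_i-t_i)_+\in J$.

Let $\pi$ be a representation of $A$ with kernel $J$, extended unitally to $\widetilde A$.
Let $e$ be a finite-rank element far out in a quasicentral approximate unit of the compact operators.
Then $\theta''=e\pi(\cdot)e$ is an $(F,\eta)$-model, and $\rk_{s_i}\theta''(a_i)\geq1$ whenever $(a_i-t_i)_+\notin J$.
Moreover, $\rk_{t_i}\theta''(a_i)=0$ unless $(a_i-s_i)_+\notin J$, in which case the upper bound is infinite.
So the direct sum of $\theta'$ and sufficiently many copies of $\theta''$ has the required properties.
\end{proof}

\begin{prp}\label{prp:diag}
Let $A$ be separable, nuclear and $\cZ$-stable.
Then there are, for each $n$, finitely many c.p.c.\ maps $\theta_{n,k}$ from $\widetilde A$ to matrix algebras, and elements $x_{n,k}'\ll x_{n,k}$ in $\Cu(A)$, such that:
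\begin{enumerate}
\item For $a,b\in\widetilde A$ we have $\lim_n\max_k\|\theta_{n,k}(1)\theta_{n,k}(ab)-\theta_{n,k}(a)\theta_{n,k}(b)\|=0$.
\item Given a positive contraction $a\in A$, $0<s<t$ and $r<1$, for almost all $n$ we have
\[
\sum_k\rk_t(\theta_{n,k}(a))\,x_{n,k}\leq[(a-s)_+],\qquad
r\cdot[(a-t)_+]\leq\sum_k\rk_s(\theta_{n,k}(a))\,x_{n,k}'.
\]
\end{enumerate}
\end{prp}
\begin{proof}
Fix $F$, $\eta$, $\eps\in(0,1)$, and finitely many triples $(a_i,s_i,t_i)$ as in Lemma~\ref{lma:model}.
Let $\chi_0(s)=\min(1,2s)$ and $\chi_1(s)=(2s-1)_+$.

Consider an $(F,\eta)$-model $\theta$, and put $l_i=\rk_{s_i}\theta(a_i)$ and $u_i=\rk_{t_i}\theta(a_i)$.
Consider also contractions $w_0,v_i\in A$ and $w_i\in\overline{(a_i-s_i)_+A}$.
Set
\[
b:=\Big|w_0\prod_{i:\,u_i\neq0}\chi_1(w_i^*w_i)\Big|^2,\qquad
g:=\Big(\big(-l_i\,v_i\chi_1(b)v_i^*\big)_i,\ \big(u_i\,\chi_0(w_iw_i^*)\big)_i\Big).
\]
Let $\mathcal G$ be the set of all such $g$.
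Let $y=((-a_i')_i,(1)_i)$, where $a_i'=\min(1,(a_i-t_i)_+/\eps)$.
We check the conditions of Lemma~\ref{lma:factor}.
By Kaplansky's density theorem, $g$ stays in the weak${}^*$-closure of $\mathcal G$ when the contractions are taken from the corresponding weak${}^*$-closures in $A^{**}$.
Multiplying all of them by $z$ gives condition~(1).

Let $M$ be a factor with functionals $(\omega_i),(\omega_i')$ as in condition~(2).
We may assume that $A$ acts nontrivially, and hence generates $M$.
Let $X_i\leq P_i$ be the supports of $(a_i-t_i)_+$ and $(a_i-s_i)_+$ in $M$.
It suffices to show that $\sum_i\omega_i(X_i)\leq\sum_i\omega_i'(1)$.
Let $\theta$ be a model, and let $e\in M$ be a projection with $e\precsim P_i$ whenever $u_i\neq0$.
Taking $w_0=e$, and partial isometries for $v_i$ and $w_i$, we get
\begin{equation}\label{eq:pigeon}
\sum_il_i\sup\{\omega_i(e'):e'\precsim e\}\leq\sum_{i:\,u_i\neq0}u_i\inf\{\omega_i'(e'):e\sim e'\leq P_i\},
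\end{equation}
where $e'$ ranges over projections.

Assume that $M$ is of type III.
Lemma~\ref{lma:model} gives $\theta$ with $l_i>0$ if $X_i\neq0$, and with $u_i=0$ if $P_i=0$.
For every $\sigma$-finite $e$, the right side of \eqref{eq:pigeon} is zero.
Hence $\omega_i(X_i)=0$ for all $i$.

Assume that $M$ is semifinite.
Take $e\neq0$ minimal in type I, and of small trace in type II.
Let $X_i'\leq X_i$ be finite projections, and let $r<1$.
Lemma~\ref{lma:model} gives $\theta$ and $w$ with $wl_i\geq r\tau(X_i')$ and $wu_i\leq\tau(P_i)$.
Put $m_i=\tau(X_i')/\tau(e)$ and $n_i=\tau(P_i)/\tau(e)$.
The projection $X_i'$ is a sum of $\lceil m_i\rceil$ projections subequivalent to $e$.
The projection $P_i$ contains $\lfloor n_i\rfloor$ orthogonal copies of $e$, and the $i$-th infimum is zero if $n_i=\infty$.
Multiplying \eqref{eq:pigeon} by $w/\tau(e)$, we obtain
\[
r\sum_{m_i>0}\frac{m_i}{\lceil m_i\rceil}\,\omega_i(X_i')\leq\sum_{0<n_i<\infty}\frac{n_i}{\lfloor n_i\rfloor}\,\omega_i'(1).
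\]
The fractions equal $1$ in type I, and they tend to $1$ as $\tau(e)\to0$ in type II.
Letting $r\to1$ and $X_i'\nearrow X_i$ proves condition~(2).

We get a combination $\sum_kc_kg^{(k)}\leq y+\eps$ with $c_k>0$.
Let $\theta_k$ and $b_k$ belong to $g^{(k)}$, and let $\tau\in T(A)$.
The first group of inequalities gives
\[
(1-\eps)\,d_\tau((a_i-t_i-\eps)_+)\leq\tau((a_i'-\eps)_+)\leq\sum_kc_k\rk_{s_i}(\theta_k(a_i))\,d_\tau((b_k-\tfrac12)_+).
\]
In the second group, the $i$-th sum lies in the hereditary subalgebra generated by $(a_i-s_i)_+$, and its norm is at most $1+\eps$.
If $u_i\neq0$, then $d_\tau(b)\leq d_\tau(\chi_1(w_i^*w_i))\leq\tau(\chi_0(w_iw_i^*))$.
Hence
\[
\sum_kc_k\rk_{t_i}(\theta_k(a_i))\,d_\tau(b_k)\leq(1+\eps)\,d_\tau((a_i-s_i)_+).
\]
Set $x_k:=\frac{c_k}{1+\eps}\cdot[b_k]$ and $x_k':=\frac{c_k}{1+2\eps}\cdot[(b_k-\frac12)_+]$.
Then $x_k'\ll x_k$.
Since soft elements are compared by their ranks, we have
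\[
\sum_k\rk_{t_i}(\theta_k(a_i))x_k\leq[(a_i-s_i)_+],\qquad
\tfrac{1-\eps}{1+2\eps}\cdot[(a_i-t_i-\eps)_+]\leq\sum_k\rk_{s_i}(\theta_k(a_i))x_k'.
\]
Now let $\eta,\eps\to0$, and let $F$ and the set of triples increase to countable dense sets.
The second estimate in \eqref{eq:cut1}, used in $A$ and in the matrix algebras, gives statement~(2) for all $a,s,t$.
\end{proof}

\subsection{Approximate lifts and comparison}

\begin{dfn}
Let $A$ be $\cZ$-stable.
A \emph{profile} is a decreasing family $(G_t)_{t\in(0,1)}$ in $\Cu[\Cu(A),\Cu(B)]$ such that $G_t=\sup_{t'>t}G_{t'}$ and $G_t(1\cdot x)=G_t(x)$, and such that $G_t(r\cdot x')\ll G_s(r\cdot x)$ whenever $s<t$, $x'\ll x$ and $r>0$ is rational.
\end{dfn}

\begin{prp}\label{prp:approx}
Let $A$ be separable, nuclear, stable and $\cZ$-stable, let $B$ be a \ca, and let $(G_t)$ be a profile.
Then there are positive contractions $y_{n,k}\in B\otimes\KK$ such that the maps $\varphi^{(n)}=\bigoplus_k\theta_{n,k}\otimes y_{n,k}$ define an order-zero map $\varphi\colon A\to(B\otimes\KK)_\infty$ with $\Cu[\varphi_t]=\iota G_t$ for all $t\in(0,1)$.
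\end{prp}
\begin{proof}
Given $z_n\ll\dots\ll z_0$ in $\Cu(B)$, there is a positive contraction $y$ with $z_{j+1}\leq[(y-\frac jn)_+]\leq z_j$ for $j<n$.
Indeed, choose cut-downs $c_j$ of representatives of $z_j$, and $\delta>0$, such that $z_{j+1}\leq[(c_j-\delta)_+]$.
By R{\o}rdam's lemma we may successively replace $c_{j+1}=v^*v$ by an element $vv^*$ in the hereditary subalgebra of $(c_j-\delta)_+$.
Then $y=\frac1n\sum_{j<n}\min(1,c_j/\delta)$ satisfies $[(y-\frac jn)_+]=[c_j]$.

Choose $x_{n,k}'=x^{(n)}\ll\dots\ll x^{(0)}=x_{n,k}$, and apply this to $z_j=G_{(j+1)/(n+2)}(x^{(j)})$.
We obtain $y_{n,k}$ such that, for fixed $t<t'$ in $(0,1)$, for almost all $n$ and all $k$,
\[
G_{t'}(x_{n,k}')\leq[(y_{n,k}-t)_+]\quad\text{and}\quad[(y_{n,k}-t')_+]\leq G_t(x_{n,k}).
\]
By Proposition~\ref{prp:diag}(1), the map $\varphi$ has order zero.

Let $a\in A$ be a positive contraction.
Diagonalize $\theta_{n,k}(a)$ and use Proposition~\ref{prp:diag}(2).
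For $s<t<t'$ and almost all $n$, we get
\[
[(\varphi^{(n)}(a)-t')_+]\leq\sum_k\rk_{t'}(\theta_{n,k}(a))[(y_{n,k}-t')_+]\leq G_t([(a-t)_+])\ll G_s([a]).
\]
Similarly, for $s<u$, $t<t'$, $r<1$ and almost all $n$,
\[
[(\varphi^{(n)}(a)-st)_+]\geq\sum_k\rk_s(\theta_{n,k}(a))[(y_{n,k}-t)_+]\geq G_{t'}(r\cdot[(a-u)_+]).
\]
By \ref{pgr:seq}, and after taking suprema, we obtain
\[
\iota G_{t'}([(a-u)_+])\leq[(\varphi(a)-t)_+]\leq\iota G_t([a])\qquad\text{whenever }t<ut'.
\]
Given $b\in A_+$ and $\eps>0$, take $a=\min(1,b/\eps)$.
Then $[a]=[b]$, and $[(b-\eps)_+]\leq[(a-u)_+]$ for all $u<1$.
Together with \eqref{eq:cut2}, this shows for $t<t'$ that
\[
\iota G_{t'}([(b-\eps)_+])\leq[\varphi_t(b)]\quad\text{and}\quad[\varphi_{t'}((b-\eps)_+)]\leq\iota G_t([b]).
\]
Taking suprema over $\eps$ and $t'$ finishes the proof.
\end{proof}

\begin{thm}\label{thm:comp}
Let $A$ be separable, nuclear and $\cZ$-stable, let $B$ be a \ca, and let $\varphi,\psi\colon A\to B\otimes\KK$ be order-zero maps.
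Assume that there are $c<1$ and $\delta>0$ with $\Cu[\varphi](x)\leq\Cu[\psi_\delta](c\cdot x)$ for all $x\in\Cu(A)$.
Then $\varphi\precsim\psi$.
\end{thm}
\begin{proof}
We may assume that $A$ is stable.
Maps are extended to stabilizations and sequence algebras without change of notation.
Choose $c'>c$ and $r>1$ with $c'r<1$.
Let $m(a)=\gamma(a\otimes e)$, where $e\in\cZ$ is a positive contraction of rank $c'$.
Decreasing $\delta$, we may assume that $c\cdot x\leq\Cu[m_\delta](x)$ for all $x$.

Apply Proposition~\ref{prp:approx} to the profile $G_t(x)=(1-t)r\cdot x$ from $\Cu(A)$ to itself.
We get $\Theta=(\bigoplus_k\theta_{n,k}\otimes y_{n,k})_n\colon A\to(A\otimes\KK)_\infty$ with $\Cu[\Theta](x)=\iota(r\cdot x)$.
Corollary~\ref{cor:exact} gives $\id_A\precsim\Theta$ and $m\Theta\precsim\id_A$.
By Lemma~\ref{lma:basic}(1), $\varphi\precsim\varphi\Theta$ and $\psi m\Theta\precsim\psi$.

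For $\eps>0$ and every positive contraction $y\in A\otimes\KK$, the assumption and \eqref{eq:cut2} give
\[
[(\varphi(y)-\eps)_+]\leq[\varphi((y-\eps)_+)]\leq[\psi_\delta m_\delta((y-\eps)_+)]\leq[(\psi m(y)-\eps\delta^2)_+].
\]
So there are $v_{n,k}$ of norm at most $(\eps\delta^2)^{-1/2}$ with $\|v_{n,k}^*\psi m(y_{n,k})v_{n,k}-\varphi(y_{n,k})\|\leq2\eps$.
The witnesses $(\bigoplus_k1\otimes v_{n,k})_n$ show that $\varphi\Theta\precsim\psi m\Theta$.
Thus $\varphi\precsim\psi$ in the sequence algebra, and it remains to pass to a coordinate.
\end{proof}

\begin{cor}\label{cor:comp}
Let $A$ be separable and nuclear, and assume that $A$ or $B$ is $\cZ$-stable.
Let $\varphi,\psi\colon A\to B\otimes\KK$ be order-zero maps with $(k+1)\Cu[\varphi]\leq k\Cu[\psi_\delta]$ for some $k\geq1$ and $\delta>0$.
Then $\varphi\precsim\psi$.
\end{cor}
\begin{proof}
Let $\frac k{k+1}<c<1$.
If $A$ is $\cZ$-stable, evaluate the inequality at $\frac ck\cdot x$ to get the hypothesis of Theorem~\ref{thm:comp}.

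Let $B$ be $\cZ$-stable.
Composing a functional on $\Cu(B\otimes\cZ)$ with $\Cu[\varphi\otimes\id_\cZ]$ and with $\Cu[\psi_\delta\otimes\id_\cZ]$, we obtain traces $\tau_1\otimes\tr$ and $\tau_2\otimes\tr$ on $A\otimes\cZ$, and $(k+1)\tau_1\leq k\tau_2$.
By strict comparison in $B\otimes\cZ$, Theorem~\ref{thm:comp} applies to $\varphi\otimes\id_\cZ$ and $\psi\otimes\id_\cZ$.
Restrict to $A\otimes1$ and compose with $\gamma$.
\end{proof}

\section{The universal coefficient theorem}\label{sec:UCT}

In this section we turn the approximate lifts into actual maps, and we prove the UCT.

\subsection{Traces associated to a morphism}

The functionals on an arbitrary codomain do not control its Cuntz semigroup, so we use a larger supply of test objects.

\begin{pgr}\label{pgr:gen}
Let $C$ be separable, nuclear and $\cZ$-stable, and let $D$ be a \ca.
The letter $\vs$ will denote a state on the positively ordered monoid $\Cu[[0,\infty],\Cu(D)]$.
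For $g\in\Cu[\Cu(C),\Cu(D)]$ and $x\in\Cu(C)$, the map $g_x(r):=g(r\cdot x)$ belongs to this monoid.
By \ref{pgr:states}, there is a trace $g^*\vs\in T(C)$ with
\[
d_{g^*\vs}(x)=\sup_{x'\ll x}\vs(g_{x'}).
\]
It is additive in $g$.
Replacing $g$ by $x\mapsto g(r\cdot x)$ multiplies it by $r$, for rational $r>0$.
For a \stHom{} $\Phi$ we write $\Phi^*\vs:=\Cu(\Phi)^*\vs$.
If $\alpha$ is a \stHom{} into $C$ from another such algebra, then $(\Phi\alpha)^*\vs=(\Phi^*\vs)\circ\alpha$, because $\Cu(\alpha)$ preserves $\ll$, suprema and the multiplication by scalars.
\end{pgr}

\begin{lma}\label{lma:gen}
Let $C$ and $D$ be as above, and let $c>0$. Then:
\begin{enumerate}
\item If $g^*\vs\leq c\,h^*\vs$ for all $\vs$, then $g(x)\leq h(c'\cdot x)$ for all $x$ and all $c'>c$.
\item Let $D=(B\otimes\KK)_\infty$, and let $\Phi,\Psi$ be \stHom{s} from $C$ into matrices over $D$.
If $c<1$ and $\Phi^*\vs\leq c\,\Psi^*\vs$ for all $\vs$, then $\Psi\approx\Phi\oplus\rho$ for another such \stHom{} $\rho$.
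\end{enumerate}
\end{lma}
\begin{proof}
(1): Choose integers $k,l\geq1$ with $c<k/l<c'$, and let $x'\ll x$.
Then $\vs(g_{x'})\leq c\,\vs(h_x)$ for all $\vs$.
By \ref{pgr:states}, $Nl\,g_{x'}\leq Nk\,h_x$ for some $N$.
Evaluating at $c'/(Nk)$, we get $g(x')\leq g(\frac{c'l}{k}\cdot x')\leq h(c'\cdot x)$.

(2): Combine (1), Theorem~\ref{thm:comp} and Lemma~\ref{lma:seq}(1).
\end{proof}

\begin{pgr}\label{pgr:smooth}
Let $A$ be separable, nuclear and $\cZ$-stable.
Fix a positive contraction $z\in\cZ$ whose distribution is Lebesgue measure on $[0,1]$; see \cite[Theorem~2.1]{Ror}.
Define endomorphisms $\sigma_t$, for $t\in[0,1]$, and $\Delta$ of $CA$ by
\[
(\sigma_tf)(s)=f(ts),\qquad\Delta(g\otimes a)(s)=\gamma(a\otimes g(sz)).
\]
For $\mu\in T(CA)$ we have $\mu\circ(\id\otimes\gamma)=\mu\otimes\tr$.
Therefore, for $f\geq0$,
\[
\mu(\Delta f)=\mu(\bar f),\qquad\text{where }\ \bar f(s)=\frac1s\int_0^sf(r)\,dr.
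\]
Since $\overline{\sigma_tf}\leq\bar f/t$, it follows that
\begin{equation}\label{eq:scale}
\mu\Delta\sigma_t\leq t^{-1}\mu\Delta\qquad(0<t\leq1).
\end{equation}
The classes $[(h_0-t')_+\otimes(a-\eps)_+]$, for $t'>t$ and $\eps>0$, are way-below $[(h_0-t)_+\otimes a]$ and have it as supremum.
So, for an order-zero map $\varphi\colon A\to D$,
\begin{equation}\label{eq:window}
d_{\hat\varphi^*\vs}\big((h_0-t)_+\otimes a\big)=\sup_{t'>t}d_{\Cu[\varphi_{t'}]^*\vs}(a).
\end{equation}
\end{pgr}

These numbers need not determine a trace on $CA$, since they may be infinite.
They do determine its composition with $\Delta$.

\begin{lma}\label{lma:smooth}
Let $\mu,\nu\in T(CA)$.
If $d_\mu$ and $d_\nu$ agree on $(h_0-t)_+\otimes a$ for all $t\in(0,1)$ and $a\in A_+$, then $\mu\Delta=\nu\Delta$.
\end{lma}
\begin{proof}
For $g\in C_0((0,1])_+$ we have $\mu(g\otimes a)=\iint d_\mu((g-u)_+\otimes(a-u')_+)\,du\,du'$, by Tonelli's theorem in a commutative subalgebra.
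So $\mu(g\otimes a)=\nu(g\otimes a)$ if $g$ is increasing.
An increasing function $F\in(CA)_+$ is the norm limit of the smaller functions $\sum_{i=1}^{n-1}g_i\otimes(F(\frac in)-F(\frac{i-1}n))$, where $g_i$ increases from $0$ to $1$ on $[\frac in,\frac{i+1}n]$ and is constant on either side.
Hence $\mu(F)=\nu(F)$.

Let $f\geq0$ vanish on $(0,\eps]$.
The functions $F(s)=\int_0^sf$ and $F'(s)=(\eps^{-1}-s^{-1})F(s)$ are increasing, and we have $F\leq\bar f$ and $\bar f+F'=F/\eps$.
If $\mu(F)=\infty$, then $\mu(\bar f)=\nu(\bar f)=\infty$.
Otherwise, subtraction gives $\mu(\bar f)=\nu(\bar f)$.
Every $f\geq0$ is a norm limit of smaller functions that vanish near $0$, so the result follows.
\end{proof}

\subsection{Lifting of soft elements}

The next proof uses the familiar device of absorbing a small summand by shifting it along a null-homotopy.

\begin{prp}\label{prp:lift}
In the setting of Proposition~\ref{prp:approx}, there is an order-zero map $\psi\colon A\to B\otimes\KK$ such that, for all $t\in(0,1)$ and $x\in\Cu(A)$,
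\[
\Cu[\psi_t](x)\leq G_t((1-t)\cdot x)\leq\Cu[\psi_{t^2}](x).
\]
\end{prp}
\begin{proof}
Let $\varphi$ be given by Proposition~\ref{prp:approx}, and set $\Phi:=\hat\varphi\Delta$.
Fix $N\geq2$ and a rational $\eta>0$ with $\eta N^2<1-\eta$.
Apply Proposition~\ref{prp:approx} to the profile $x\mapsto G_t((1-\eta)\cdot x)$ to get $\chi$, and set $X:=\hat\chi\Delta$.
By \eqref{eq:window} and Lemma~\ref{lma:smooth}, we have $X^*\vs=(1-\eta)\Phi^*\vs$ for all $\vs$.

Lemma~\ref{lma:gen}(2) gives $\Phi\approx X\oplus\rho$.
Then $\rho^*\vs\leq\eta\,\Phi^*\vs$:
where $\Phi^*\vs$ is finite this follows by subtraction, and elsewhere it is trivial.
By \eqref{eq:scale},
\[
\Big(\bigoplus_{j=1}^{N-1}\rho\sigma_{j/N}\Big)^*\vs\leq\eta N^2\,\Phi^*\vs=\frac{\eta N^2}{1-\eta}\,X^*\vs.
\]
Apply Lemma~\ref{lma:gen}(2) again.
Since $\sigma_0=0$ and $\sigma_1=\id$, we obtain $X'$ with
\[
X\approx X'\oplus\bigoplus_{j=1}^N\rho\sigma_{(j-1)/N}\quad\text{and}\quad\Phi\approx X'\oplus\bigoplus_{j=1}^N\rho\sigma_{j/N}.
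\]
At $f\in CA$, the right sides differ by at most $\max_j\|\sigma_{j/N}f-\sigma_{(j-1)/N}f\|$, which tends to $0$ as $N\to\infty$.

Every reparametrization $\vartheta^*\varphi$ also satisfies $\Cu[(\vartheta^*\varphi)_t]=\iota G_t$.
So the argument applies to $\vartheta^*\Phi$ with the same $X$.
Letting $N\to\infty$, we get $\Phi\approx\vartheta^*\Phi$.
By Lemma~\ref{lma:seq}(3), $\Phi$ is unitarily equivalent to $\hat\psi$ for an order-zero map $\psi\colon A\to B\otimes\KK$.

Finally, $\iota G_t((1-t)\cdot[a])$ is the class of $\hat\varphi\big((h_0-t)_+\otimes\gamma(a\otimes(z-t)_+)\big)$.
The asserted inequalities follow from
\[
(h_0\otimes z-t)_+\precsim(h_0-t)_+\otimes(z-t)_+\precsim(h_0\otimes z-t^2)_+,
\]
since $\iota$ is an order-embedding.
\end{proof}

\begin{thm}\label{thm:UCT}
Let $A$ be a separable, nuclear \ca, let $B$ be a \ca, and assume that $A$ or $B$ is $\cZ$-stable. Then:
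\begin{enumerate}
\item Every soft element of $\ihom{\Cu(A),\Cu(B)}$ equals $\Cu(\varphi)$ for some order-zero map $\varphi\colon A\to B\otimes\KK$.
\item If $\varphi,\psi\colon A\to B\otimes\KK$ are order-zero maps and $\Cu(\varphi)$ is soft, then $\varphi\preccurlyeq\psi$ if and only if $\Cu(\varphi)\leq\Cu(\psi)$.
\end{enumerate}
Thus, $\kappa$ is an order-isomorphism over the soft part of $\ihom{\Cu(A),\Cu(B)}$.
\end{thm}
\begin{proof}
(2): The forward implication always holds.
Conversely, given $\eps>0$, softness provides $k$ and $\delta$ with $(k+1)\Cu[\varphi_\eps]\leq k\Cu[\psi_{2\delta}]$.
By Corollary~\ref{cor:comp}, $\varphi_\eps\precsim\psi_\delta$.

(1): Let $[f]$ be soft.
Since maps on $A\otimes\KK$ can be restricted to a corner, we may assume that $A$ is stable.

First let $A$ be $\cZ$-stable.
Then $G_t(x):=\sup_{\lambda<1-t}f_\lambda(\lambda\cdot x)$ is a profile, by \ref{pgr:Z}.
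Let $\psi$ be as in Proposition~\ref{prp:lift}.
Clearly $\Cu(\psi)\leq[f]$.
Given $\lambda$, choose $k$ and $\mu$ with $(k+1)f_\lambda\leq kf_\mu$, and let $\frac k{k+1}<c<1$.
Evaluating at $\frac ck\cdot x$, we get $f_\lambda(x)\leq f_\mu(c\cdot x)$ for all $x$.
Hence $f_\lambda\leq\Cu[\psi_{t^2}]$ for small $t$, and $\Cu(\psi)=[f]$.

Now let $B$ be $\cZ$-stable, and let $j\colon\Cu(A)\to\Cu(A\otimes\cZ)$ be induced by $a\mapsto a\otimes1$.
We claim that each soft element of $\Cu(A\otimes\cZ)$ is the supremum of a $\ll$-increasing sequence of elements $r\cdot j(x)$.
The set of such suprema contains every $r\cdot j(x)$, and it is closed under increasing suprema by the usual diagonal argument.
Since soft elements are ordered by their ranks, the claim follows from the two increasing limits
\[
\tau(a)=\lim_n2^{-n}\sum_{i\geq1}d_\tau((a-i2^{-n})_+),\qquad d_{\tau\otimes\tr}(b)=\lim_n\tau\big((\id\otimes\tr)(b^{1/n})\big),
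\]
valid for positive contractions $a\in A$ and $b\in A\otimes\cZ$.

For $y\in\Cu(A\otimes\cZ)$, write $1\cdot y=\sup_nr_n\cdot j(x_n)$, and set $f_\lambda'(y):=\sup_nr_n\cdot f_\lambda(x_n)$.
If $\xi$ is a functional on $\Cu(B)$ and $\xi f_\lambda=d_\tau$, then the values of $\xi$ on this sequence increase to $d_{\tau\otimes\tr}(y)$.
So the sequence is increasing, and $f_\lambda'$ is a well-defined generalized $\Cu$-morphism with $f_\lambda'j=1\cdot f_\lambda$.

Let $\lambda<\mu$ and $y'\ll y$.
By the claim, there are $r'<r$ and $x'\ll x$ with $\lambda\cdot y'\leq r'\cdot j(x')$ and $r\cdot j(x)\leq\mu\cdot y$.
Then
\[
\lambda\cdot f_\lambda'(y')\leq r'\cdot f_\lambda(x')\ll r\cdot f_\mu(x)\leq\mu\cdot f_\mu'(y).
\]
Thus $(\lambda\cdot f_\lambda')_\lambda$ is a path, and its class is soft.
By the first case, it is realized by an order-zero map on $A\otimes\cZ$.
The restriction of this map to $A\otimes1$ realizes $[(\lambda\cdot f_\lambda)_\lambda]$.
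This class equals $[f]$, by softness of $[f]$ and strict comparison in $\Cu(B)$.
\end{proof}

\section{Lifting the closed structure}

In this section we show that, for $\cW$-stable domains, the morphisms, the tensor product and the adjunction \eqref{eq:adj} all come from \ca{s}.

\begin{pgr}\label{pgr:W}
The algebra $\cW$ is $\cZ$-stable \cite{Jac}.
By \cite{Raz,Rob12}, nonzero endomorphisms of $\cW\otimes\KK$ are classified up to $\approx$ by the factor $r\in(0,\infty)$ by which they scale the trace, and every $r$ comes from an automorphism.
The resulting map $\mathrm{Aut}(\cW\otimes\KK)\to(0,\infty)$ is a continuous surjective homomorphism of Polish groups, and hence it is open.
So we can choose automorphisms $\beta_r$ with factor $r$ such that $\beta_r\to\id$ as $r\to1$.

Every stable, $\cW$-stable algebra $C$ inherits automorphisms $\beta_r\to\id$ with $\beta_{k/l}^{\oplus l}\approx\id^{\oplus k}$.
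All elements of $\Cu(C)$ are soft, by \cite[Theorem~5.1.2]{Rob13}.
Thus $\Cu(\beta_r)(x)=r\cdot x$ for rational $r$.
In particular, every $\Cu$-morphism $\Cu(C)\to\Cu(B)$ defines a constant profile.
\end{pgr}

\begin{lma}\label{lma:Wunique}
Let $C$ be separable, nuclear, stable and $\cW$-stable, and let $\Phi,\Psi\colon C\to(B\otimes\KK)_\infty$ be \stHom{s} with $\Phi^*\vs=\Psi^*\vs$ for all $\vs$.
Then $\Phi$ and $\Psi$ are unitarily equivalent.
\end{lma}
\begin{proof}
Given $N$, put $\eta=1/(N+2)$ and $X=\Phi\beta_{1-\eta}$.
By Lemma~\ref{lma:gen}(2), $\Psi\approx X\oplus\rho$, and as before $\rho^*\vs\leq\eta\,\Phi^*\vs$.
Since $N\eta<1-\eta$, the same lemma gives $X\approx X'\oplus\rho^{\oplus N}$.
Hence
\[
\Psi\approx X'\oplus\rho^{\oplus(N+1)}\approx X'\oplus(\rho\beta_{1+1/N})^{\oplus N}.
\]
At $c\in C$, the last map differs from $X'\oplus\rho^{\oplus N}$ by at most $\|\beta_{1+1/N}(c)-c\|$, and $X$ differs from $\Phi$ by at most $\|\beta_{1-\eta}(c)-c\|$.
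Letting $N\to\infty$, we get $\Phi\approx\Psi$.
Now use Lemma~\ref{lma:seq}(2).
\end{proof}

For the existence of \stHom{s} we glue two cones, following an idea of Tikuisis, White and Winter \cite{TWW}.

\begin{thm}\label{thm:W}
Let $A$ be separable, nuclear and $\cW$-stable, and let $B$ be a \ca. Then:
\begin{enumerate}
\item The map $\kappa\colon\Cu(A,B)\to\ihom{\Cu(A),\Cu(B)}$ is an order-embedding.
\item Every $\Cu$-morphism $\alpha\colon\Cu(A)\to\Cu(B)$ is induced by a \stHom{} $A\to B\otimes\KK$, which is unique up to approximate unitary equivalence.
\end{enumerate}
\end{thm}
\begin{proof}
We may assume that $A$ is stable.

(1): If $\Cu[\varphi_\eps]\leq\Cu[\psi_{2\delta}]$, then Theorem~\ref{thm:comp} gives $\varphi_\eps\beta_r\precsim\psi_\delta$ for rational $r<1$.
Letting $r\to1$, we get $\varphi_\eps\precsim\psi_\delta$.

(2): Uniqueness follows from Lemma~\ref{lma:Wunique}.
Put $D=(B\otimes\KK)_\infty$.
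Apply Proposition~\ref{prp:approx} to the constant profile $\alpha$ to get $\varphi$, and set $\Phi=\hat\varphi\Delta$.
Given $\vs$, write $\tau=(\iota\alpha)^*\vs$.
By \eqref{eq:window}, Lemma~\ref{lma:smooth} applies to the traces $\hat\varphi^*\vs$ and $f\mapsto\tau(f(1))$.
Hence
\[
(\Phi^*\vs)(f)=\tau\Big(\int_0^1f(s)\,ds\Big)\qquad(f\in(CA)_+).
\]
Let $\Psi\colon C_0([0,1),A)\to D$ be the composition of $\Phi$ with the flip $s\mapsto1-s$.
By Lemma~\ref{lma:Wunique}, after conjugating $\Psi$ by a unitary, $\Phi$ and $\Psi$ agree on $C_0((0,1),A)$.

Let $p\in C([0,1],M_2)$ be a projection that equals $e_{11}$ on $[0,\frac13]$ and $e_{22}$ on $[\frac23,1]$.
Extending $\Phi$ and $\Psi$ to matrices, define $\Lambda\colon C([0,1],A)\to M_2(D)$ by
\[
\Lambda(f):=\Phi(h_0fp)+\Psi((1-h_0)fp).
\]
Then $\Lambda(f)=\Phi(fp)$ if $f(0)=0$, and $\Lambda(f)=\Psi(fp)$ if $f(1)=0$.
Every function is the sum of one supported in $[0,\frac13]$, one supported in $[\frac23,1]$, and one vanishing at both endpoints.
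Functions of the first two kinds are sent to orthogonal corners of $M_2(D)$.
For every other pair, one of the two formulas applies to both functions.
Therefore $\Lambda$ is a \stHom.

Let $\Lambda_0$ be the restriction of $\Lambda$ to the constant functions.
Since $p$ is unitarily equivalent to $e_{11}$, we have
\[
(\Lambda_0^*\vs)(a)=(\Phi^*\vs)(h_0\otimes a)+(\Psi^*\vs)((1-h_0)\otimes a)=\tau(a).
\]
As $x=\sup_{r<1}r\cdot x$ for $x\in\Cu(A)$, Lemma~\ref{lma:gen}(1) gives $\Cu(\Lambda_0)=\iota\alpha$.
The same then holds for each $\vartheta^*\Lambda_0$.
By Lemmas~\ref{lma:Wunique} and~\ref{lma:seq}(3), $\Lambda_0$ is unitarily equivalent to a \stHom{} into $M_2(B\otimes\KK)\cong B\otimes\KK$, and this map induces $\alpha$.
\end{proof}

The following formula was known, for instance, when one factor is an AF-algebra;
see \cite[Section~6.4]{APT18}.

\begin{thm}\label{thm:Kunneth}
Let $A$ be separable, nuclear and $\cW$-stable, and let $B$ be a \ca.
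Then the $\Cu$-morphism $\Xi\colon\Cu(A)\otimes\Cu(B)\to\Cu(A\otimes B)$ given by $[a]\otimes[b]\mapsto[a\otimes b]$ is an isomorphism.
\end{thm}
\begin{proof}
We may assume that $A$ and $B$ are stable.
Using Proposition~\ref{prp:diag}, for a positive contraction $c\in A\otimes B$ we put
\[
c_{n,k}:=(\theta_{n,k}\otimes\id)(c),\qquad w_n(c,t):=\sum_kx_{n,k}\otimes[(c_{n,k}-t)_+].
\]
The maps $\theta_{n,k}\otimes\id$ define an order-zero map from $A\otimes B$ to $(c_0(B\otimes\KK))_\infty$.
So, if $c\precsim c'$ and $t>0$, then by \ref{pgr:seq} there is $t'>0$ with $w_n(c,t)\leq w_n(c',t')$ for almost all $n$.

Let $w=\sum_i[a_i]\otimes[b_i]$ be a finite sum, where $a_i$ and $b_i$ are positive contractions and the $b_i$ are orthogonal.
Put $c=\sum_ia_i\otimes b_i$.
For $s,t>0$, $r<1$ and almost all $n$, Proposition~\ref{prp:diag}(2) gives
\[
w_n(c,t)\leq w\quad\text{and}\quad\sum_i\big(r\cdot[(a_i-2s)_+]\big)\otimes[(b_i-s)_+]\leq w_n(c,s^2).
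\]
Consequently, $\Xi(w)\leq\Xi(w')$ implies $w\leq w'$ for two such sums.
Each element of $\Cu(A)\otimes\Cu(B)$ is the supremum of a $\ll$-increasing sequence of such sums; see \cite[Chapter~6]{APT18}.
Hence the $\Cu$-morphism $\Xi$ is an order-embedding.

Apply Proposition~\ref{prp:approx} to the constant profile $\id_{\Cu(A)}$ to get $\Theta=(\bigoplus_k\theta_{n,k}\otimes y_{n,k})_n$.
For rational $r<1$, Corollary~\ref{cor:exact} gives $\beta_r\precsim\Theta$ and $\Theta\beta_r\precsim\id_A$.
Thus $\id_A\precsim\Theta\precsim\id_A$.
By Lemma~\ref{lma:basic}(2) and nuclearity of $A$, each positive contraction $c\in A\otimes B$ is Cuntz equivalent to $(\bigoplus_ky_{n,k}\otimes c_{n,k})_n$ in $(A\otimes B\otimes\KK)_\infty$.
Given $\eps>0$, we therefore find $\delta>0$ such that, for almost all $n$,
\[
[(c-\eps)_+]\leq\Xi\Big(\sum_k[(y_{n,k}-\delta)_+]\otimes[(c_{n,k}-\delta)_+]\Big)\leq\sum_k[(y_{n,k}\otimes c_{n,k}-\delta^2)_+]\leq[c].
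\]
Applying this to the cut-downs of $c$, we see that $[c]$ is the supremum of an increasing sequence in the range of $\Xi$.
As $\Xi$ is an order-embedding, $[c]$ is in its range.
\end{proof}

\begin{cor}\label{cor:adj}
Let $A$ and $A'$ be separable, nuclear \ca{s}, one of which is $\cW$-stable, and let $B$ be a \ca.
Then there is a natural bijection
\[
\Hom(A\otimes A',B\otimes\KK)/{\approx}\ \cong\ \Cu\big(\Cu(A),\ihom{\Cu(A'),\Cu(B)}\big).
\]
\end{cor}
\begin{proof}
Apply Theorem~\ref{thm:W}(2) to $A\otimes A'$, then Theorem~\ref{thm:Kunneth}, and then \eqref{eq:adj}.
\end{proof}

\section{Beyond the soft part}

In this section we determine the range of $\kappa$ for unital, classifiable \ca{s}, and we show that the restrictions to soft elements and to nuclear domains are needed in general.

\subsection{Simple \texorpdfstring{\ca{s}}{C*-algebras}}

We use the following result from \cite[Corollary~C]{CGSTW}.
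Let $C$ be unital, separable and nuclear, satisfying the Rosenberg-Schochet UCT, and let $B$ be unital, simple, separable, nuclear and $\cZ$-stable.
Then every morphism of Elliott invariants that sends traces on $B$ to faithful traces on $C$ is induced by a unital \stHom{} $C\to B$.

We also use the description of $\Cu(B)$ for stably finite such $B$; see \cite{BPT,ERS}.
Each nonzero element is either compact or soft, but not both.
The compact elements form the cancellative, algebraically ordered monoid $V(B)$, and a sum with a nonzero soft summand is soft.
A strict inequality of ranks at all tracial states implies an inequality in $\Cu(B)$.

\begin{thm}\label{thm:simple}
Let $A$ and $B$ be unital, simple, separable, nuclear and $\cZ$-stable.
Then every noncompact element of $\ihom{\Cu(A),\Cu(B)}$ has exactly one preimage under $\kappa$.
If $A$ satisfies the Rosenberg-Schochet UCT, then $\kappa$ is surjective.
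\end{thm}
\begin{proof}
If $B$ is purely infinite, then every element of the internal-hom is idempotent, hence soft, and Theorem~\ref{thm:UCT} applies.
So let $B$ be stably finite, and let $[f]\neq0$.
We extend $f$ to irrational parameters by taking suprema.
The elements $y_\lambda:=f_\lambda([1])$ are $\ll$-increasing, so each has bounded rank.
For a tracial state $\tau$ on $B$, the functional $d_\tau f_\lambda$ thus comes from a bounded trace $\tau_\lambda$ on $A$.
In particular, $A$ is stably finite.

\smallskip\noindent
\emph{Existence for noncompact elements.}
Suppose that $y_\lambda$ is eventually constant.
Then so are the traces $\tau_\lambda$.
For large $\lambda$, the map $f_\lambda$ preserves compact elements, as these are summands of multiples of $[1]$, and it preserves soft elements.
Comparable elements of the same kind and of equal rank coincide.
So $f_\lambda$ is eventually constant, and $[f]$ is compact.

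Let $[f]$ be noncompact, so that $y_\lambda$ is not eventually constant.
For $\lambda<\mu$, the rank of $y_\lambda$ is everywhere smaller than that of $y_\mu$ if $y_\mu$ is nonzero and soft, or if the two are distinct compact elements.
Hence there is a sequence $\lambda_n\nearrow1$ along which $\tau_{\lambda_n}(1)$ is strictly increasing for every $\tau$.

Let $F_n(\tau)$ be the average of $\tau_\lambda$ over $[\lambda_{2n},\lambda_{2n+1}]$, and put $F_0=0$.
For $a\in A_+$, the function $\tau\mapsto F_n(\tau)(a)$ is affine and lower semicontinuous.
For $a=1$ it is continuous, by dominated convergence, because $\limsup_{\tau'\to\tau}\tau'_\lambda(1)\leq\tau_\mu(1)$ for $\lambda<\mu$.
Considering $a$ and $1-a$, we see that $F_n$ is continuous.
Thus $R_n:=F_n-F_{n-1}$ is a continuous affine map with values in the nonzero bounded traces on $A$.

Choose $c_{n,j}>0$, for $1\leq n\leq j$, such that $\sum_{n\leq j}c_{n,j}=1$ for each $j$, and such that $\sum_jc_{n,j}\sup_\tau R_j(\tau)(1)<\infty$ for each $n$.
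Let $m_j$ be normalized Lebesgue measure on $[\frac1{j+1},\frac1j]$.
The traces $\sum_{j\geq n}c_{n,j}\,m_j\otimes R_j(\tau)$ on $C_n:=C_0((0,\frac1n],A)$ are faithful, uniformly bounded, and continuous and affine in $\tau$.
For a large integer $k$, they extend to faithful traces of total mass $k$ on $\widetilde C_n$.
The algebra $\widetilde C_n$ is homotopy equivalent to $\CC$.
So it satisfies the Rosenberg-Schochet UCT, its $K$-theory is generated by the unit, and these traces are realized by a unital \stHom{} $\widetilde C_n\to M_k(B)$.

Let $\varphi$ be the direct sum of the associated order-zero maps, whose norms are $\frac1n$.
Then $d_\tau(\varphi_{1/(j+1)}(a))=d_{F_j(\tau)}(a)$.
For nonzero positive matrices $a$ over $A$, these numbers are finite and strictly increasing in $j$.
Since $\tau_{\lambda_{2j}}\leq F_j(\tau)\leq\tau_{\lambda_{2j+1}}$, strict comparison yields
\[
f_{\lambda_{2j}}\leq\Cu[\varphi_{1/(j+2)}]\leq f_{\lambda_{2j+5}}.
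\]
Hence $\Cu(\varphi)=[f]$.

\smallskip\noindent
\emph{Uniqueness for noncompact elements.}
Let $\Cu(\varphi)\leq\Cu(\psi)$ with $\Cu(\varphi)$ noncompact, and let $\eps>0$.
The spectrum of $h_\varphi$ meets $(0,\eps)$, for otherwise $\Cu[\varphi_t]$ would be constant for small $t$.
So $\chi:=g(\varphi)\neq0$ for some $[0,1]$-valued continuous $g$ with compact support in $(0,\eps)$.
Then $\Cu[\varphi_\eps]+\Cu[\chi]\leq\Cu[\psi_\delta]$ for some $\delta>0$.

By simplicity, $\chi(a)$ is full for each nonzero $a\in A_+$.
Thus Corollary~\ref{cor:exact} gives $\varphi_\eps\precsim\bigoplus_n2^{-n}\chi$.
On a given finite set, $\varphi_\eps$ is therefore close to $v^*\chi^{\oplus N}(\cdot)v$ for some $N$ and $v$.
Choose $\eta>0$ with $2\eta N\leq1-\eta$, and a positive contraction $e\in C^*(z)\subseteq\cZ$ with $d_{\tr}(e)=1-\eta$ and $d_{\tr}(1-e)=2\eta$.
On the finite set, $\varphi_\eps\otimes1$ is equally close to the first map in
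\[
\varphi_\eps\otimes e+v^*\chi^{\oplus N}(\cdot)v\otimes(1-e)\ \precsim\ (\varphi_\eps\otimes e)\oplus\big(\chi^{\oplus N}\otimes(1-e)\big)\ \precsim\ \psi_\delta\otimes1.
\]
Here the last step is Corollary~\ref{cor:exact}, with $c=1-\eta$.
So $\varphi_\eps\otimes1\precsim\psi_\delta\otimes1$, and composing with $\gamma$ gives $\varphi_\eps\precsim\psi_\delta$.
Thus $\varphi\preccurlyeq\psi$.

\smallskip\noindent
\emph{Compact elements.}
Let $\alpha$ be a nonzero $\Cu$-morphism, and write $\alpha([1])=[p]$ for a projection $p$.
Then $\alpha$ gives compatible maps on $K_0$ and on traces for the algebras $A$ and $p(B\otimes\KK)p$.
If $A$ satisfies the Rosenberg-Schochet UCT, these maps and the zero map on $K_1$ are induced by a unital \stHom.
It agrees with $\alpha$ on compact elements and on ranks, and so it induces $\alpha$.
\end{proof}

\subsection{Examples}\label{sec:exa}

\begin{exa}
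The map $\kappa$ need not be injective.
Let $A$ be a stably finite algebra as in Theorem~\ref{thm:simple} that satisfies the Rosenberg-Schochet UCT and has $K_1(A)\neq0$.
It has a unital endomorphism $\varphi$ that is the identity on $K_0$ and on traces, and that is zero on $K_1$.
Then $\Cu(\varphi)=\Cu(\id_A)$.
Witnesses in $A$ for $\varphi\precsim\id_A$ would be approximate isometries, and hence close to unitaries by finiteness.
This would force $K_1(\varphi)=\id$.
\end{exa}

\begin{exa}
The map $\kappa$ need not be surjective, even for $A=\cW$.
Let $B$ be a unital, simple AF-algebra with exactly two extremal tracial states $\tau_1$ and $\tau_2$.
For $r\in\Cu(\cW)=[0,\infty]$, let $f_\lambda(r)$ be the soft element of $\Cu(B)$ with ranks $(r,\lambda r)$.
This defines a path.

Suppose that $\Cu(\varphi)=[f]$, and let $a\in\cW$ be strictly positive, of rank $1$.
Then $d_{\tau_1}(\varphi_t(a))=1$ for all $t$ in some interval $(0,t_0]$.
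As $\tau_1$ is faithful, $g(\varphi)=0$ for every $g$ with compact support in $(0,t_0)$.
So $d_{\tau_2}(\varphi_t(a))$ is constant for $t<t_0$.
However, these numbers are smaller than $1$ and have supremum $1$, a contradiction.
\end{exa}

\begin{exa}
Nuclearity cannot be weakened to exactness.
Let $A=C^*_r(\mathbb F_2)$, with its unique tracial state $\tau$, and let $B=\cZ$.
The maps $\lambda d_\tau$, with values in the soft part of $\Cu(\cZ)$, form a path whose class is soft and nonzero.
But every order-zero map $\varphi\colon A\to\cZ\otimes\KK$ vanishes.
Otherwise, cutting $\pi_\varphi$ by a spectral projection of $h_\varphi$ in the tracial representation would embed the group von Neumann algebra of $\mathbb F_2$ into the hyperfinite $\mathrm{II}_1$-factor.
\end{exa}

\begin{exa}\label{exa:WW}
Define $\varphi,\psi\colon c_0(\NN)\to\KK$ by $\varphi(a)=\mathrm{diag}(2^{-n}a_n)$ and $\psi(a)=\mathrm{diag}(a_n)$.
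Then $\varphi\precsim\psi\precsim\varphi$.
Each $\varphi_t$ annihilates almost all minimal projections, so $\Cu(\varphi)\neq\Cu(\psi)$.
Thus $\varphi\mapsto\Cu(\varphi)$ does not factor through the semigroup $WW(A,B)$ of \cite{BTZ}.
This answers the question in \cite[Remark~6.10]{APT} in the negative.
\end{exa}

We do not know whether the remaining regularity hypothesis is needed.

\begin{pbm}
Does Theorem~\ref{thm:UCT} hold when neither $A$ nor $B$ is $\cZ$-stable?
\end{pbm}

\end{document}
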